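\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Np}{N_{\mathrm{par}}}
\newcommand{\Nr}{N_{\mathrm{rad}}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\sgn}{\mathrm{sgn}}

\title{Reduced Forms of Higher Variational Equations and the Classification of Integrable Real Polynomial Potentials of Degree at Least Five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $V$ be a real polynomial of degree $k\geq5$ on the Euclidean space $\R^n$, $n\geq 2$, which is not a sum of polynomials on two orthogonal proper subspaces. We prove that the Hamiltonian $\frac12|\dot q|^2+V(q)$ is integrable by rational first integrals if and only if it separates in ellipsoidal or paraboloidal coordinates, possibly degenerate. There is no genericity hypothesis, and no upper bound on $n$, on $k$ or on the degree of the integrals. For homogeneous real polynomials of degree $k\geq5$ we classify the meromorphically integrable ones, and we show that the Morales--Ramis--Sim\'o condition is sufficient for integrability. The bound $k\geq5$ is sharp.
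\end{abstract}

\section{Introduction}

We use the differential Galois theory of variational equations to determine the polynomial potentials $V$ for which
$$H=\tfrac12|\dot q|^2+V(q),\qquad q\in\R^n,$$
is integrable.

The theorem of Morales, Ramis and Sim\'o \cite{MRS} asserts that the variational equations of an integrable system, of every order, have Galois groups with abelian Lie algebra. Aparicio-Monforte and Weil \cite{AW} proposed to test this condition by putting the equations into reduced form. They treated the first order for two degrees of freedom, and higher orders were treated in \cite{ADW}. These algorithms examine one system at one order. To classify potentials one has to control all orders for a whole family at once.

The classification problem has mostly been studied for homogeneous polynomials; it is formulated for every $n$ and every degree $k$ in \cite{Pr}. In the plane, direct searches (see \cite{Hi}) gave three families with a quadratic integral, namely the Cartesian family, the radial family and the parabolic family of \cite{RDG}. They also gave some exceptional potentials of degrees $3$ and $4$. Nakagawa and Yoshida \cite{NY} showed that for $k\geq5$ integrals of degree $3$ or $4$ in the momenta give no further real example. Without a bound on the integrals, the main tool has been the restriction of Yoshida \cite{Yo} and of Morales and Ramis \cite{MR} on the eigenvalues of the Hessian along a straight line orbit. With it, Maciejewski and Przybylska treated $n=2$, $k=3,4$ \cite{MP04,MP05}. Przybylska treated $n=k=3$, and proved that for given $n$ and $k$ a generic integrable potential has only finitely many possible spectra \cite{Pr}. The closest results to ours are due to Combot \cite{Co13,Co16}. Using variational equations of all orders, he classified the planar homogeneous potentials having a multiple Darboux point, and the planar real analytic ones of negative degree. We know of no complete classification for any degree $k\geq5$, even for real homogeneous polynomials in two variables.

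In this article we treat all real polynomials of degree $k\geq5$, homogeneous or not, in any number of variables. We show that a rationally integrable potential is an orthogonal sum of classical separable potentials and of an integrable potential of degree at most $4$ (Theorem \ref{main}). A homogeneous potential of degree $k\geq5$ is meromorphically integrable exactly when it is an orthogonal sum of one-dimensional, radial and parabolic potentials (Theorem \ref{homog}). We do not classify the potentials of degrees $3$ and $4$.

Two ideas are taken from Combot \cite{Co13,Co16}. One is to work along a direction where the potential is extremal on the sphere, which bounds the eigenvalues. The other is to compare $V$ with a known integrable potential at the first order where they differ, by integrating over commutators of loops. In several variables this comparison does not suffice. Some couplings between eigenvalues escape it, and some spectra have no integrable model to compare with. We handle these cases with a reduced form, in which the obstructions become sums of squares.

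The article is organized as follows. Section 2 recalls the separable potentials and the Morales--Ramis--Sim\'o theorem. Section 3 constructs the reduced form. Section 4 removes four eigenvalues which occur only for $k=5$; it is not needed when $k\geq6$. Section 5 splits off a separable summand from $V$, and Section 6 deduces the classification. An appendix proves two known facts in the form that we use.

\section{Background material}

\subsection{Integrable potentials}

A \emph{potential} is a real polynomial on $\R^n$. The scalar product and $|q|^2$ are extended bilinearly to $\C^n$, and $\omega$ is the symplectic form of $\C^{2n}$. We write $V=V'\oplus V''$ if $V(q',q'')=V'(q')+V''(q'')$ for an orthogonal decomposition of $\R^n$. If this happens for no proper decomposition, $V$ is \emph{indecomposable}.

\begin{defn}
A potential is \emph{rationally} (resp.\ \emph{meromorphically}) \emph{integrable} if it has first integrals $f_1,\dots,f_r$, rational (resp.\ meromorphic) on $\C^{2n}$, such that $\bigcap\ker df_i$ is isotropic at a generic point.
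\end{defn}

This includes Liouville integrability, where $f_1,\dots,f_n$ are independent and in involution. Multiplying $V$ by a non-zero constant amounts to a complex rescaling of time and does not affect integrability.

\begin{lem}\label{sum}
Let $V'$ be rationally integrable. Then $V'\oplus V''$ is rationally integrable if and only if $V''$ is.
\end{lem}

\begin{proof}
By \cite[Theorem 1.4]{Bo}, for a polynomial vector field there is a rational map whose very general fibres are the Zariski closures of the very general orbits. So a potential is rationally integrable if and only if $\omega$ vanishes on such a closure. For $V'\oplus V''$, this closure $Z$ is irreducible and dominates the closures $Z'$, $Z''$ of the two projected orbits. We have $\omega=\omega'+\omega''$, and $\omega'$ vanishes on $Z'$. Hence $\omega$ vanishes on $Z$ if and only if $\omega''$ vanishes on $Z''$.
\end{proof}

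\subsection{Separable polynomials}

Write $q=(x,y)\in\R\times\R^{n-1}$. For a real symmetric matrix $A$ of size $n$, resp.\ $n-1$, define polynomials $E^A_j$, resp.\ $P^A_j$, by
\begin{align*}
\sum_{j\geq0}E_j^A\sigma^j&=\Big(1-\sigma\langle(1-\sigma A)^{-1}q,q\rangle\Big)^{-1},\\
\sum_{j\geq0}P_j^A\sigma^j&=\Big(1-\sigma x-\tfrac14\sigma^2\langle(1-\sigma A)^{-1}y,y\rangle\Big)^{-1}.
\end{align*}
A potential is \emph{ellipsoidal} (resp.\ \emph{paraboloidal}) if, after a Euclidean motion, it is a linear combination of the $E_j^A$ (resp.\ the $P_j^A$) for one matrix $A$. These potentials are classical, see \cite{EEKT,KBM}. They separate in ellipsoidal or paraboloidal coordinates, which degenerate when $A$ has multiple eigenvalues. They are Liouville integrable with polynomial integrals of degree at most $2$ in $\dot q$ (see the Appendix).

We will need their first terms:
\begin{align}
E_j^A&=|q|^{2j}+(j-1)|q|^{2j-4}\langle Aq,q\rangle+\text{terms of lower degree},\label{Ej}\\
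P_j^0&=\sum_i\binom{j-i}{i}4^{-i}x^{j-2i}|y|^{2i}=x^j+\tfrac{j-1}4x^{j-2}|y|^2+O(|y|^4).\label{Pj}
\end{align}
The leading form of $P_j^A$ is $P_j^0$, and its part of degree $j-1$ is $\frac{j-2}4x^{j-3}\langle Ay,y\rangle+O(|y|^4)$.

\subsection{Holonomy along a straight line}

From now on $V=V_k+\dots+V_0$ has degree $k\geq5$, with $V_j$ homogeneous of degree $j$. A \emph{Darboux direction} is a critical point $c$ of $V_k$ on the real unit sphere with $V_k(c)\neq0$. We normalize $V_k(c)=\frac12$ and write $q=xc+y$, with $y\in N:=c^\perp$ and $p=\dot y$. Then
$$V_k=\tfrac12x^k+\tfrac12x^{k-2}\langle\Lambda y,y\rangle+\sum_{m\geq3}x^{k-m}U_m(y),$$
where $\Lambda$ is real symmetric and $U_m$ is a real form of degree $m$.

Put $V^\varepsilon=\sum_j\varepsilon^{k-j}V_j$, and consider the motion in $V^\varepsilon$ with energy $\frac12$. For $\varepsilon=0$ it has the orbit
$$\Gamma:\quad y=p=0,\quad \dot x=w,\quad w^2=1-x^k.$$
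On $\Gamma$ we set $dt=dx/w$ and $D=d/dt$. Near $\Gamma^*:=\Gamma\setminus\{xw=0\}$ we take $x$ as independent variable. The equations become $dy=\{y,K\}$, $dp=\{p,K\}$, where $\{y_i,p_i\}=1$ and
\begin{equation}\label{K}
K=\big(w-\sqrt{w^2-\cE}\big)dx=\Big(\frac{\cE}2+\frac{\cE^2}{8w^2}+\cdots\Big)dt,\qquad \cE=|p|^2+2V^\varepsilon-x^k.
\end{equation}
Integration along a loop $\gamma$ of $\Gamma^*$ gives a germ of diffeomorphism $\rho(\gamma)$ in the variables $(y,p,\varepsilon)$, the \emph{holonomy}. It preserves $\varepsilon$ and is symplectic in $(y,p)$.

\begin{defn}
We say that $V$ is \emph{abelian along $c$} if its holonomy group has an abelian subgroup of finite index.
\end{defn}

The following is a version of the theorem of \cite{MRS}. It is proved in the Appendix.

\begin{thm}\label{MRS}
If $V$ is rationally integrable, or if $V$ is homogeneous and meromorphically integrable, then $V$ is abelian along each Darboux direction.
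\end{thm}

Suppose $V$ is abelian along $c$. Then so is $V_k$, by setting $\varepsilon=0$. So is every translate of $V$, since its holonomy is conjugate to $\rho$. Finally, so is $V'$ if $V=V'\oplus V''$, $V''(0)=0$ and $c$ lies in the space of $V'$. For this, start the orbits with $q''=\dot q''=0$ and project them.

We will often compare $V$ with a second potential $V^0$ having the same $c$ and $\Lambda$. If $\varphi$ and $\varphi^0$ are the flows of $K$ and $K^0$, then $(\varphi^0)^{-1}\varphi$ is the flow of $(K-K^0)\circ\varphi^0$. Give $y,p$ the \emph{order} $1$ and $\varepsilon$ the order $k+1$. The term of lowest order of $V^\varepsilon-V^{0,\varepsilon}$ has the form $\varepsilon^{k-j}x^{j-m}U(y)$, where $U$ is a form of degree $m$. If $\nu\geq3$ is its order, we get
\begin{equation}\label{Mel}
\begin{gathered}
\rho^0(\gamma)^{-1}\rho(\gamma)=\mathrm{id}+X_{M_\gamma}+(\text{order}\geq\nu),\\
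M_\gamma=\varepsilon^{k-j}\oint_\gamma x^{j-m}U(y(t))\,dt .
\end{gathered}
\end{equation}
Here $X_M$ is the Hamiltonian field of $M$, and $y(t)$ is the general solution of the normal variational equation $D^2y=-x^{k-2}\Lambda y$.

\subsection{The normal variational equation}

Let $c$ be a \emph{maximal direction}, that is, a point where $|V_k|$ is largest on the unit sphere. Then $V_k\leq\frac12|q|^k$, so each eigenvalue $\mu$ of $\Lambda$ satisfies $\mu\leq k/2$. In the variable $x^k$, the equation
\begin{equation}\label{NVE}
D^2y=-\mu x^{k-2}y
\end{equation}
is hypergeometric. Its exponent differences at $0,1,\infty$ are
$$\frac1k,\qquad\frac12,\qquad\tau=\frac1{2k}\sqrt{(k-2)^2+16\mu}.$$
By the lists of Schwarz and Kimura \cite{Ki}, used as in \cite{MR}, its monodromy can be virtually abelian only if $\tau$ is congruent modulo $\mathbb Z$ to $\frac12$ or $\frac12\pm\frac1k$, or if $k=5$ and $\tau$ is congruent to $\pm\frac13$ or $\pm\frac25$. The inequality $\mu\leq k/2$ reads $\tau^2\leq(\frac12+\frac1k)^2$. So if $V$ is abelian along $c$, only the following cases occur.

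\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c||c|c|c|c|}\hline
eigenspace&$N_0$&$\Np$&$\Nr$&$N_\tau$ (only for $k=5$)\\\hline
$\mu$&$0$&$\frac{k-1}4$&$\frac k2$&$\frac1{16}(100\tau^2-9)>0$\\\hline
$\tau$&$\frac12-\frac1k$&$\frac12$&$\frac12+\frac1k$&$\frac13,\ \frac25,\ \frac35,\ \frac23$\\\hline
\end{tabular}
\end{center}

We call the last four values \emph{icosahedral}. For them the solutions of (\ref{NVE}) are algebraic, and the projective monodromy group is $A_5$.

\section{Reduced form of the higher variational equations}

\subsection{Integrals on the Fermat curve}

Define $a,b$ by $a^k=1+w$, $b^k=1-w$, $ab=x$. They generate a finite unramified cover $\cC$ of $\Gamma^*$. We have $Da=-\frac12b^{k-1}$ and $Db=\frac12a^{k-1}$. Hence $a,b$ solve (\ref{NVE}) for $\mu=\frac{k-1}4$, with Wronskian $1$. Put
$$\eta(i,j)=a^{i-1}b^{j-1}dt,\qquad ds=dt/x^2.$$
Then
$$dt=\eta(1,1),\quad ds=\eta(-1,-1),\quad d(a^i)=-\tfrac i2\eta(i,k),\quad d(b^j)=\tfrac j2\eta(k,j).$$
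Multiplying $a$ and $b$ by $k$-th roots of unity gives automorphisms of $\cC$. Under them, $\eta(i,j)$ has the \emph{character} $(i,j)$ modulo $k$. Non-exact forms with distinct characters are independent in $H^1(\cC)$.

\begin{lem}\label{beta}
If $k$ divides neither $i$ nor $j$, and $i+j\notin\{0,-k,-2k,\dots\}$, then $\eta(i,j)$ is not exact.
\end{lem}

\begin{proof}
This form is proportional to $(1+w)^{i/k-1}(1-w)^{j/k-1}dw$. The Pochhammer contour lifts to a loop of $\cC$. The period on that loop is a non-zero multiple of $1/\big(\Gamma(1-\frac ik)\Gamma(1-\frac jk)\Gamma(\frac{i+j}k)\big)$, where $\Gamma(\cdot)$ is Euler's function.
\end{proof}

Given finitely many potentials that are abelian along $c$, we fix a subgroup $\Pi$ of finite index in $\pi_1(\cC)$ on which all their holonomies are abelian. A \emph{commutator} means a loop $[\gamma,\delta]$ with $\gamma,\delta\in\Pi$. Every holomorphic form has period zero on a commutator. In particular the primitives $t,s$, taken to vanish at the base point, return to their initial values, and we may integrate by parts without boundary terms. Moreover
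\begin{equation}\label{comm}
\oint_{[\gamma,\delta]}\Big(\int\eta\Big)\eta'=\pm\Big(\oint_\gamma\eta\oint_\delta\eta'-\oint_\delta\eta\oint_\gamma\eta'\Big).
\end{equation}
The loops of $\Pi$ span $H_1(\cC,\C)$. So (\ref{comm}) is non-zero for some commutator as soon as $\eta,\eta'$ are independent in $H^1(\cC)$.

\subsection{The reduced form and an abelianity criterion}\label{redsec}

In this subsection $\varepsilon=0$. If icosahedral eigenvalues are present, $\cC$ is replaced by a finite unramified cover on which their solutions are single-valued. Independence in cohomology is preserved by such a cover.

We introduce canonical coordinates on each eigenspace.
\begin{itemize}
\item On $N_0$ we keep the coordinates and call them $(z,p_z)$.
\item On $\Nr$ we put $y=x\theta$, $p=w\theta+L/x$.
\item On $\Np$ and $N_\tau$ we put $y=y_1u+y_2v$, $p=(Dy_1)u+(Dy_2)v$, where $y_1,y_2$ are solutions of (\ref{NVE}) with Wronskian $1$. On $\Np$ we take $(y_1,y_2)=(a,b)$.
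\end{itemize}
The Hamiltonian becomes $K_2+K_3+\cdots$. Here $K_m$ is a form of degree $m$ whose coefficients are regular $1$-forms on $\cC$, and
$$K_2=\tfrac12|p_z|^2dt+\tfrac12|L|^2ds.$$

Choose a complement $\cH\simeq H^1(\cC)$ to the exact forms which contains $dt$ and $ds$. Let $f$ be a form of degree $m\geq3$ whose coefficients are regular functions on $\cC$. The canonical transformation generated by $f$ keeps $K_2,\dots,K_{m-1}$ and replaces $K_m$ by
\begin{equation}\label{gauge}
K_m-df-\{f,K_2\},
\end{equation}
where $d$ acts on the coefficients. The operator $\{\cdot,K_2\}$ raises the degree in $(p_z,L)$ by one. By induction on that degree, we can choose $f$ so that (\ref{gauge}) has all its coefficients in $\cH$. Two properties of this step will be used.
\begin{itemize}
\item The terms of $K_m$ free of $(p_z,L)$ change only by exact forms.
\item The step acts separately on terms of different degrees in $(z,p_z)$, in $(\theta,L)$, or in any of the vectors $u$, $v$.
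\end{itemize}
Doing this for $m=3,4,\dots$ gives a formal Hamiltonian $K^{\mathrm{red}}$ with coefficients in $\cH$, which we call a \emph{reduced form}. For a linear functional $\ell$ on $H^1(\cC)$ we put $F_\ell=\ell(K^{\mathrm{red}})$. This is a series with constant coefficients.

The next statement adapts the reduced forms of \cite{AW,ADW} to Hamiltonians. Its proof is the usual argument for unipotent connections, see \cite{Ko,Ch}.

\begin{prop}\label{crit}
If $V_k$ is abelian along $c$, then $\{F_\ell,F_{\ell'}\}=0$ for all $\ell,\ell'$.
\end{prop}

\begin{proof}
Work modulo terms of degree $>m$. The $F_\ell$ generate a Lie algebra $\mathfrak n$. It acts faithfully on jets, and it acts by nilpotent operators because the quadratic parts commute and are nilpotent. The holonomy of $K^{\mathrm{red}}$ is conjugate to $\rho$ and lies in $\exp\mathfrak n$. Modulo $[\mathfrak n,\mathfrak n]$, its logarithm along $\gamma$ is $\oint_\gamma K^{\mathrm{red}}$. For $\gamma\in\Pi$ these logarithms span $\mathfrak n/[\mathfrak n,\mathfrak n]$, so they generate $\mathfrak n$. They commute, so $\mathfrak n$ is abelian.
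\end{proof}

The term of lowest degree of a series $F_\ell$ will be called an \emph{initial form}. Initial forms commute with each other. We will combine this with the following consequence of reality. If $U$ is a non-constant real form, then
\begin{equation}\label{pos}
\{U(u),U(v)\}=\langle\nabla U(u),\nabla U(v)\rangle\not\equiv0,
\end{equation}
as one sees by taking $u=v$ real.

\subsection{Exact polynomials}

Let each of $\tau,\tau'$ be $\frac12$ or icosahedral. Let $(y,p)$ and $(y',p')$ be scalar variables, on which $D$ acts by $Dy=p$, $Dp=-\mu x^{k-2}y$, and likewise with $\mu'$. A polynomial $\Phi(x,w,y,p,y',p')$ is called \emph{exact} if $\Phi\,dt$ is exact whenever $y,y'$ are replaced by solutions. Put $\Psi=x^{2k-4}y^4$.

\begin{lem}\label{exact}
\begin{enumerate}
\item If $\tau$ is icosahedral, neither $x^2y^2$ nor $x^3y^2$ is exact.
\item If $\tau$ is icosahedral and $x^2y^2y'$ is exact, then $(\tau,\tau')=(\frac25,\frac12)$.
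\item No non-trivial linear combination of $x^{k-4}y^4$ and $\Psi$ is exact.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Phi$ be one of these polynomials and suppose it is exact. Take primitives and average them over the cover of $\Gamma$. This gives $\Phi=Df$, where $f$ has the same degrees as $\Phi$ in $(y,p)$ and in $(y',p')$, and has coefficients in $\C(x,w)$. These coefficients solve a linear differential system with no singular point on the affine curve $\Gamma$, so they are polynomials in $x,w$.

Consider the degree in $(x,y,y')$ modulo $k$ and the degree in $(w,p,p')$ modulo $2$. For this grading $\Phi$ is homogeneous and $D$ has degree $(-1,1)$, so we may take $f$ homogeneous. Give $x,y,y'$ the weight $2$ and $w,p,p'$ the weight $k$. Let $d$ be the least weight of a polynomial representing $f$. Since $D$ raises weights by $k-2$, we have
$$d=\mathrm{weight}(\Phi)-(k-2)+2ki\quad\text{for some integer }i\geq0.$$

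Suppose $i>0$. The top part $\bar f$ of $f$ is then non-zero on the curve $w^2=-x^k$, and satisfies $D\bar f=0$ there. On a branch of this curve, (\ref{NVE}) has the solutions $x^\sigma$ with $\sigma=\frac{2-k}4\pm\frac{k\tau}2$. Substitute general solutions in $\bar f$. Each monomial in the constants of integration is multiplied by a constant times $x^{d/2+\sum(\sigma_l-1)}$, where $l$ runs over the factors $y,y'$ of $\Phi$. One of these exponents must vanish. So, for some signs,
\begin{equation}\label{res}
d=\sum_l\Big(\frac{k+2}2\pm k\tau_l\Big).
\end{equation}

1. Here $k=5$, and (\ref{res}) gives $d\leq7+\frac{20}3<15$. So $i=0$ and $d\leq7$. Then $f$ is a multiple of $yp$. But $D(yp)$ contains $p^2$.

2. Here $d=7+10i$, and no cubic monomial has odd weight $\leq7$. So (\ref{res}) holds, and it gives $d\leq\frac{21}2+10$. Hence $d=17$, and $\frac{13}2\pm5\tau'\in\{0,\pm10\tau\}$. Since $10\tau$ has odd denominator, $\tau'=\frac12$. Then $10\tau=4$.

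3. Here $d\equiv k+2$ modulo $2k$. The right side of (\ref{res}) is $2k+4$ plus one of $0,\pm2k\tau,\pm4k\tau$. For $\tau=\frac12$ it is congruent to $4$ modulo $k$. For icosahedral $\tau$ it is never an odd integer. So $i=0$ and $d\leq3k+2$. Then $f$ is a combination of $yp^3$, $x^{k-2}y^3p$ and $x^{k-3}wy^4$. Now
\begin{equation}\label{three}
\begin{aligned}
D(yp^3)&=p^4-3\mu x^{k-2}y^2p^2,\\
D(x^{k-2}y^3p)&=3x^{k-2}y^2p^2+(k-2)x^{k-3}wy^3p-\mu\Psi,\\
D(x^{k-3}wy^4)&=4x^{k-3}wy^3p+(k-3)x^{k-4}y^4-\tfrac32(k-2)\Psi.
\end{aligned}
\end{equation}
No non-trivial combination of these is free of $p$.
\end{proof}

Write $\equiv$ for equality modulo exact expressions and multiples of $x^{k-4}y^4$. From (\ref{three}),
\begin{equation}\label{classes}
x^{k-3}wy^3p\equiv\tfrac38(k-2)\Psi,\qquad x^{k-2}y^2p^2\equiv\Big(\frac\mu3-\frac{(k-2)^2}8\Big)\Psi .
\end{equation}
For $\cE=p^2+\mu x^{k-2}y^2$ one computes
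$$D\Big(\frac{x\cE^2}w\Big)=\frac k2\,\frac{\cE^2}{w^2}-\frac{k-2}2\,\cE\,(p^2-3\mu x^{k-2}y^2).$$
Together with (\ref{three}) and (\ref{classes}), this gives the class of the quartic term of (\ref{K}):
\begin{equation}\label{kin}
\frac{\cE^2}{8w^2}\equiv-\kappa\Psi,\qquad\kappa=\frac{(k-2)\mu}{8k}\Big(\frac{8\mu}3+\frac{(k-2)^2}8\Big)>0.
\end{equation}

\section{Elimination of the icosahedral eigenvalues}

In this section $k=5$ and $\varepsilon=0$.

\subsection{The finite Galois group}

Let $S_\tau$ be the space of solutions of (\ref{NVE}), for $\tau\in\{\frac13,\frac25,\frac12,\frac35,\frac23\}$. These spaces generate a finite Galois extension of $\C(x^5)$, with group $\cG$. We take for $\cC$ the corresponding cover of $\Gamma^*$. Define characters of $\cG$ by $g(x)=\chi(g)x$ and $g(w)=\sgn(g)w$.

A direct computation shows that
$$T=xD+\big(\tfrac34-\tfrac52\tau\big)w$$
maps $S_\tau$ onto $S_{1-\tau}$. Since $gT=\sgn(g)Tg$, we have $S_{1-\tau}\simeq S_\tau\otimes\sgn$.

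The $A_5$-extensions of $\C(x^5)$ attached to $\tau=\frac13$ and $\tau=\frac25$ are distinct, because their ramification indices at infinity are $3$ and $5$. The extension $\C(a,b)$ is solvable. So the subgroup of $\cG$ fixing $a,b$ maps onto $A_5\times A_5$. It acts faithfully on $S_{1/3}\oplus S_{2/5}$, with determinant $1$ on each summand. As the binary icosahedral group is perfect, this subgroup is a product $G_1\times G_2$ of two copies of it. We write $[d]$ for the $d$-th symmetric power of the natural representation of a factor. It is irreducible for $d\leq5$.

We note a consequence of Schur's lemma:
\begin{equation}\label{twist}
\text{if a $\cG$-module $B$ is irreducible under $G_1\times G_2$, then $B\not\simeq B\otimes\sgn$.}
\end{equation}
Indeed, an isomorphism would commute with $G_1\times G_2$, so it would be scalar.

Let $\cG$ act on the original normal variables by $g(y)=\chi(g)y$ and $g(p)=\sgn(g)p$. It then acts linearly on the coordinates of Section \ref{redsec}. The coordinates $(u,v)$ of $N_\tau$ span copies of $S_\tau^*\otimes\chi$. Both $\omega$ and $K$ are multiplied by $\chi\,\sgn$. We choose $\cH$ stable under $\cG$, and we choose primitives equivariantly. Then $K^{\mathrm{red}}$ is also multiplied by $\chi\,\sgn$, and $\ell\mapsto F_\ell$ is equivariant up to this character.

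\subsection{Reduction of the cubic and quartic terms}

\begin{prop}\label{ico}
If $V_5$ is abelian along a maximal direction, then $\Lambda$ has no icosahedral eigenvalue.
\end{prop}

\begin{proof}
Suppose $N_\tau\neq0$. Put $S=S_\tau$, and let $G_1$ be the factor acting on $S$. For a real vector $e\in N_\tau$, the \emph{plane of $e$} is the set of points $(ye,pe)$ with $y,p$ scalars. Its points correspond to the solutions $y\in S$. Let $e_0$, $e_{\mathrm{rad}}$ and $e_{\tau'}$ be the components of $\nabla U_3(e)$ in $N_0$, $\Nr$ and $N_{\tau'}$, where $N_{1/2}=\Np$. Recall that $K_3=x^2U_3\,dt$.

\medskip\noindent\emph{Step 1: $e_0=e_{\mathrm{rad}}=0$.}
Along the plane of $e$, the terms of $K_3$ linear in $z$ and $\theta$ are
$$\langle e_0,z\rangle\,x^2y^2dt+\langle e_{\mathrm{rad}},\theta\rangle\,x^3y^2dt .$$
By Lemma \ref{exact}, the class of $x^2y^2dt$ is non-zero for some $y$. It has type $[2]$ under $G_1$, so there is an $\ell$ which is non-zero on it and kills $dt$ and $ds$. The cubic part of $F_\ell$ commutes with the initial form $|p_z|^2$. Hence its terms free of $p_z$ are free of $z$. This gives $e_0=0$. The same argument with $x^3y^2dt$ and $|L|^2$ gives $e_{\mathrm{rad}}=0$.

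\medskip\noindent\emph{Step 2: $e_{\tau'}=0$ unless $(\tau,\tau')=(\frac25,\frac12)$.}
If $\ell,\ell'$ kill $dt$ and $ds$, the cubic parts of $F_\ell,F_{\ell'}$ commute. Evaluate their bracket at the point $y$ of the plane of $e$. We obtain
\begin{equation}\label{wedge}
\sum_{\tau'}|e_{\tau'}|^2\;[x^2y^2y_1^{\tau'}dt]\wedge[x^2y^2y_2^{\tau'}dt]=0
\end{equation}
in the exterior square of $H^1(\cC)/\langle dt,ds\rangle$. Here $y_1^{\tau'},y_2^{\tau'}$ is the chosen basis of $S_{\tau'}$.

Let $B_{\tau'}$ be the span of the classes $[x^2y^2y'dt]$, for $y\in S$ and $y'\in S_{\tau'}$. Up to a character independent of $\tau'$, it is a quotient of the module in the following table.
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|}\hline
$\tau'$&$\cG$-module&type under $G_1\times G_2$\\\hline
$\frac12$&$\Sym^2S\otimes S_{1/2}$&two copies of $[2]\otimes[0]$\\
$\tau$&$\Sym^3S$&$[3]\otimes[0]$\\
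$1-\tau$&$\Sym^3S\otimes\sgn$&$[3]\otimes[0]$\\
the two other values&$\Sym^2S\otimes S_{\tau'}$&$[2]\otimes[1]$\\\hline
\end{tabular}
\end{center}
To justify the third line, take $y,\tilde y,\hat y\in S$. Then $yT\tilde y-\tilde yTy$ is a constant times $x$, and $x^3\hat y\,dt$ is exact by (\ref{NVE}). So the class of $x^2\hat y\,y\,(T\tilde y)\,dt$ is symmetric in the three solutions.

The five modules are irreducible under $\cG$; for the first one this holds because $S_{1/2}$ is irreducible. By the last column and (\ref{twist}), they are pairwise non-isomorphic. So the $B_{\tau'}$ and $\langle dt,ds\rangle$ are in direct sum, and each term of (\ref{wedge}) vanishes. If $B_{\tau'}\neq0$, it is isomorphic to the module in the table. The two classes in the corresponding term are then independent for $y\neq0$, and $e_{\tau'}=0$. By Lemma \ref{exact}, $B_{\tau'}=0$ is possible only for $(\tau,\tau')=(\frac25,\frac12)$.

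\medskip\noindent\emph{Step 3: the quartic term on the plane of $e$.}
Let $\tau=\frac25$, so that $\mu=\frac7{16}$. Put
$$Y=\tfrac23(16xp^2-8wyp-x^4y^2).$$
Then $DY=\frac23(8wp^2+4x^4yp-\frac12x^3wy^2)$ and $D^2Y+x^3Y=-x^2y^2$. The eigenvalue on $\Np$ is $1$, so
$$D(Yp'-y'DY)=x^2y^2y'.$$
By polarization, we get a cubic $f$ which removes the component of $K_3$ of degree $2$ in $N_\tau$ and degree $1$ in $\Np$. We start the reduction with this $f$, which has the character $\chi\,\sgn$. On the plane of $e$, it adds $\frac12\{K_3,f\}=\frac12|e_{1/2}|^2x^2y^2Y\,dt$ to $K_4$. By (\ref{classes}),
$$\tfrac12x^2y^2Y\equiv\tfrac13\Big(-16\cdot\tfrac{47}{48}-8\cdot\tfrac98-1\Big)\Psi=-\tfrac{77}9\Psi .$$
For the other values of $\tau$ we have $e_{1/2}=0$ and there is nothing to remove.

Now $K_3$ has degree at most $1$ in the variables of $N_\tau$. So the rest of its reduction does not change $K_4$ on the plane of $e$. By (\ref{kin}), on this plane
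\begin{equation}\label{Q}
K_4^{\mathrm{red}}\equiv Q(e)\,\Psi\,dt,\qquad Q(e)=-\kappa|e|^4-\tfrac{77}9|e_{1/2}|^2 .
\end{equation}
The two terms have the same sign. Hence $Q$ is a non-zero real quartic form on $N_\tau$.

\medskip\noindent\emph{Step 4: two initial forms that do not commute.}
By Lemma \ref{exact} and Schur's lemma, the classes of $xy^4dt$ and of $\Psi\,dt$ span two independent copies of one irreducible $\cG$-module, of type $[4]$ under $G_1$. Choose functionals $\ell_1,\ell_2$ which kill the other isotypic components of $H^1(\cC)$ and all the classes $xy^4dt$. We may require that, for $y=y_1u+y_2v$ with $u,v$ scalars,
$$\ell_1(\Psi\,dt)=u^4,\qquad\ell_2(\Psi\,dt)=v^4 .$$
The series $F_{\ell_i}$ lie in a single isotypic component of $\cG$, of type $[4]$ under $G_1$. This type does not occur in degree less than $4$ in the variables of $N_\tau\oplus N_{1-\tau}$. So the $F_{\ell_i}$ have no terms of degree less than $4$, and their quartic parts involve only these variables.

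Among the quartics in the variables of $N_\tau$ alone, the part of type $[4]$ is $\Sym^4N_\tau^*\otimes\Sym^4S^*$. Its elements are determined by their restrictions to the planes of the vectors $e$. By (\ref{Q}), the components of $F_{\ell_1},F_{\ell_2}$ of bidegree $(4,0)$ in $(N_\tau,N_{1-\tau})$ are therefore $Q(u)$ and $Q(v)$. In bidegree $(3,1)$, the part of type $[4]$ is twisted by $\sgn$. By (\ref{twist}), the $F_{\ell_i}$ have no component of this bidegree. Hence the bracket of their initial forms restricts to $\{Q(u),Q(v)\}$ on the variables of $N_\tau$. It is non-zero by (\ref{pos}), which contradicts Proposition \ref{crit}.
\end{proof}

\section{Reduction and separability}

Throughout this section $V$ has degree $k\geq5$ and is abelian along a maximal direction $c$. By Proposition \ref{ico}, $N=N_0\oplus\Np\oplus\Nr$. The curve $\cC$ is again the cover generated by $a$ and $b$.

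\subsection{The kernel of $\Lambda$ splits off}

\begin{prop}\label{split}
We have $V=V'\oplus V''$, with $V'$ defined on $N_0^\perp$ and $V''$ on $N_0$.
\end{prop}

\begin{proof}
Write $q=(q',z)$ with $z\in N_0$, and put $V^0=V(q',0)+V(0,z)-V(0)$. Suppose $V\neq V^0$, and apply (\ref{Mel}) to a commutator $\gamma$. Since $\rho(\gamma)=\mathrm{id}$, we get $\rho^0(\gamma)=\mathrm{id}-X_{M_\gamma}+\cdots$.

Under $V^0$, the variables $(z,p_z)$ follow an autonomous flow. The time $\mathsf T$ spent along the lift of $\gamma$ is a holomorphic germ in $(y,p,\varepsilon)$. It vanishes at the origin because $\oint_\gamma dt=0$. Taylor's formula gives
$$z\circ\rho^0(\gamma)-z=\mathsf T\cdot\big(p_z+(\text{order}\geq2)\big).$$
Comparing the terms of lowest order, we see that $\partial M_\gamma/\partial p_z$ vanishes for $p_z=0$. So $M_\gamma$ has no term of degree one in $p_z$.

In (\ref{Mel}) we have $y(t)=(z+tp_z)+(au+bv)+x(\theta+sL)$. Take a non-zero component of $U$, of degrees $\alpha,\beta,l$ in $N_0,\Np,\Nr$. Every monomial of $V-V^0$ involves both $q'$ and $z$, so $1\leq\alpha<j$. Look at its contribution to $M_\gamma$ of degree $1$ in $p_z$, degree $\beta'\leq\beta$ in $v$ and degree $l'\leq l$ in $L$. No other component contributes to these monomials. So, on every commutator,
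\begin{equation}\label{van}
\oint t\,s^{l'}\,\eta(j+1-\alpha-\beta',\ j+1-\alpha-\beta+\beta')=0 .
\end{equation}
In each case below, one of these integrals is a non-zero multiple of $\oint t\,\eta$. The form $\eta$ is not exact, by Lemma \ref{beta}, and its character is not $(1,1)$. This contradicts (\ref{comm}).

If $j-\alpha\leq k-2$, take $\beta'=l'=0$. The first index of $\eta$ lies in $[2,k-1]$ and the second in $[1,k-1]$. Otherwise $j=k$, $\alpha=1$ and $\beta+l\geq2$, and there are three cases.
\begin{itemize}
\item If $\beta\geq2$, take $\beta'=1$, $l'=0$. Then $\eta=\eta(k-1,k+1-\beta)$.
\item If $\beta=1$, take $\beta'=0$, $l'=1$. The form in (\ref{van}) is proportional to $d(b^{k-1})$. Since $\oint s\,da=-\oint a\,ds=0$,
$$\oint ts\,d(b^{k-1})=-\oint t\,b^{k-1}ds+2\oint s\,da=-\oint t\,\eta(-1,k-2).$$
\item If $\beta=0$, take $l'=2$. The form is proportional to $dw$. Since $w\,dt=dx$ and $w\,ds=-d(1/x)$,
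$$\oint ts^2dw=-\oint s^2dx+2\oint ts\,d(1/x)=-2\oint t\,\eta(-2,-2).$$
\end{itemize}
So $V=V^0$.
\end{proof}

The summand $V'$ is abelian along $c$. For the rest of this section we replace $V$ by $V'$, so that $N_0=0$.

\subsection{The two remaining eigenvalues do not occur together}

We use polar coordinates on $\R c\oplus\Nr$. The radius is the independent variable; it coincides with $x$ on $\Gamma$, and in this subsection we denote it by $x$. Let $\theta$ be normal coordinates at $c$ on the unit sphere, and let $L$ be the conjugate momenta. The metric of the sphere gives $\|L\|^2=|L|^2+O(|\theta|^2|L|^2)$. This change of sections conjugates the holonomy and leaves $K_2$ unchanged, so Section \ref{redsec} applies. With $y\in\Np$, formula (\ref{K}) holds with
$$\cE=|p|^2+\tfrac{k-1}4x^{k-2}|y|^2+\frac{\|L\|^2}{x^2}+2\sum_{\beta+l\geq3}x^{k-\beta}U_{\beta,l}(y,\theta).$$
Here $U_{\beta,l}$ is a real form of degree $\beta$ in $y$ and degree $l$ in $\theta$.

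Substitute $y=au+bv$. A monomial of degrees $\beta_1,\beta_2,l'$ in $u,v,L$ then has a coefficient of character
\begin{equation}\label{char}
(1-\beta_2-l',\ 1-\beta_1-l').
\end{equation}
We choose $\cH$ and the primitives compatibly with characters, so that (\ref{gauge}) preserves this rule. Exchanging $a$ and $b$ exchanges the roles of $u$ and $v$.

\begin{prop}\label{mixed}
We have $K_3=0$, and one of $\Np$, $\Nr$ is zero.
\end{prop}

\begin{proof}
Let $m=3$, or let $m=4$ once $K_3=0$ is known. For $\beta+l=m$, the form $K_m$ contains
$$U_{\beta,l}(u,\theta)\,\eta(k+1,k+1-\beta).$$
By (\ref{char}) and $k\geq5$, no other term of $K_2+K_m$ has this character. If $\beta\neq1$, the coefficient is not exact. So $U_{\beta,l}(u,\theta)$ is zero or an initial form, and the same holds for $U_{\beta,l}(v,\theta)$. If $l>0$, commutation with the initial form $|L|^2$ forces $U_{\beta,l}=0$. By (\ref{pos}) we also get $U_{3,0}=0$.

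The only cubic term left is $U_{1,2}=\langle Q(\theta),y\rangle$, where $Q:\Nr\to\Np$ is a real quadratic map. We reduce $\langle Q(\theta),u\rangle\,\eta(k+1,k)$ by (\ref{gauge}). We have
$$\eta(k+1,k)=-\tfrac2{k+1}d(a^{k+1}),\qquad a^{k+1}ds=-2\,d(b^{-1}),\qquad b^{-1}ds=\eta(-1,-2).$$
So two steps lead to a non-zero multiple of $\langle Q(L),u\rangle\,\eta(-1,-2)$. This coefficient is not exact, and no other monomials of degree $\leq3$ have its character. Hence $\langle Q(L),u\rangle$ and $\langle Q(L),v\rangle$ commute. Their bracket is $|Q(L)|^2$, so $Q=0$. Thus $K_3=0$.

The first paragraph now gives $U_{2,2}=0$. So the only term of $K_4$ of degree $2$ in $u$ and degree $2$ in $(\theta,L)$ comes from $\cE^2/(8w^2)$. It is $|u|^2|L|^2$ times
\begin{align*}
\frac{(Da)^2+\frac{k-1}4x^{k-2}a^2}{4x^2w^2}\,dt&=\frac1{16}\Big(\frac k{w^2}-\frac2w-k+2\Big)\eta(-1,-3)\\
&=\frac38\,\eta(-1,-3)+\frac18\,d\Big(\frac1{ab^3w}\Big).
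\end{align*}
This form is not exact. By (\ref{char}), among the monomials of degree $\leq4$, only those of degree $2$ in $u$ and $2$ in $L$ have its character. If $\Np$ and $\Nr$ were both non-zero, $|u|^2|L|^2$ and $|v|^2|L|^2$ would therefore be initial forms. They do not commute.
\end{proof}

\subsection{The paraboloidal case}

\begin{prop}\label{par}
If $N=\Np\neq0$, then $V$ is paraboloidal and $V_k=\frac12P_k^0$.
\end{prop}

\begin{proof}
\emph{The quartic term.} Here $K_2=K_3=0$. Let $K_4^0$ be the quartic term for the integrable potential $\frac12P_k^0$. It is invariant under $O(N)$. Its components of the five bidegrees in $(u,v)$ have distinct characters. The coefficients of $|u|^4$ and $|v|^4$ are both exact or both non-exact, by symmetry. These two quartics do not commute, so both coefficients are exact. The same argument applies to $|u|^2\langle u,v\rangle$ and $|v|^2\langle u,v\rangle$.

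Restrict to the plane of a unit vector $e\in N$, where $u$ and $v$ become scalars. There $K_4^0=u^2v^2\eta_0$ modulo exact forms, and $\eta_0$ has character $(-1,-1)$. By (\ref{kin}) and Lemma \ref{exact}, $\eta_0$ is not exact.

For $V_k$ we have $K_4=K_4^0+x^{k-4}U(y)\,dt$, with $U$ a real quartic. If $U\neq0$, then $U(u)$ and $U(v)$ are initial forms, because $\eta(k+1,k-3)$ is not exact. This contradicts (\ref{pos}). So $K_4=K_4^0$.

\medskip\noindent\emph{Comparison with a model.} Let $V^0\neq V$ be a paraboloidal potential with leading form $\frac12P_k^0$. Define $j,m,U,\nu$ as in (\ref{Mel}). We have just shown that $\nu\geq5$. We claim that each of the following is impossible:
\begin{equation}\label{cases}
j=k;\qquad j=k-1\text{ and }m\geq3;\qquad j\leq k-2\text{ and }m\geq1.
\end{equation}

For $\gamma\in\Pi$, write $\rho(\gamma)$ and $\rho^0(\gamma)$ as time-one flows of formal Hamiltonians $h_\gamma$ and $h^0_\gamma$. Modulo series in $\varepsilon$ alone,
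$$h_\gamma^0=\oint_\gamma K_4^0+(\text{order}>4),\qquad h_\gamma=h_\gamma^0+M_\gamma+(\text{order}>\nu).$$
The brackets $\{h_\gamma,h_\delta\}$ and $\{h^0_\gamma,h^0_\delta\}$ depend only on $\varepsilon$. Since $\nu+2<2\nu-2$, the part of order $\nu+2$ of their difference gives
$$\Big\{\oint_\gamma K_4^0,\,M_\delta\Big\}=\Big\{\oint_\delta K_4^0,\,M_\gamma\Big\}.$$
The field of $K_4^0$ is tangent to the plane of $e$, so this identity restricts to that plane. Choose $e$ with $U(e)\neq0$. The coefficient of $u^{m-i}v^i$ in $M_\gamma$ is then a fixed non-zero multiple of the period of $\eta(j+1-i,\,j+1-m+i)$. Moreover
$$\{u^2v^2,u^{m-i}v^i\}=2(2i-m)\,u^{m-i+1}v^{i+1}.$$
So, for $2i\neq m$, the class of $\eta(j+1-i,\,j+1-m+i)$ is a multiple of the class of $\eta_0$. In the three cases of (\ref{cases}), take $i=0$, $i=1$ and $i=0$. The forms are
$$\eta(k+1,k+1-m),\qquad\eta(k-1,k+1-m),\qquad\eta(j+1,j+1-m).$$
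Since $m\leq j$, none of them is exact, by Lemma \ref{beta}. None has character $(-1,-1)$. This proves the claim.

\medskip\noindent\emph{Choice of the model.} The first case of (\ref{cases}) gives $V_k=\frac12P_k^0$. Take
$$V^0=\tfrac12P_k^A(x,y+y_0)+\sum_{j<k}c_jP_j^A(x,y+y_0).$$
Its part of degree $k-1$ is
$$c_{k-1}P_{k-1}^0+\tfrac{k-1}4x^{k-2}\langle y_0,y\rangle+\tfrac{k-2}8x^{k-3}\langle Ay,y\rangle+O(|y|^3).$$
We choose $c_{k-1}$, $y_0$ and $A$ so that this equals $V_{k-1}+O(|y|^3)$. We then choose $c_{k-2},\dots,c_0$ so that $V^0=V$ on the line $y=0$. If $V\neq V^0$, one of the cases (\ref{cases}) holds. Hence $V=V^0$.
\end{proof}

\subsection{The ellipsoidal case}

We now assume $N=\Nr\neq0$.

\begin{lem}\label{radial}
We have $V_k=\frac12|q|^k$. In particular $k$ is even.
\end{lem}

\begin{proof}
The function $V^0=\frac12|q|^k$ has a holomorphic branch near $\Gamma^*$, whatever the parity of $k$. In polar coordinates its Hamiltonian depends only on the radius and on $\|L\|^2$, so its holonomy is abelian. Suppose $V_k\neq V^0$. Then (\ref{Mel}) gives $\oint x^kU(\theta+sL)\,dt=0$ on all commutators. The part linear in $L$ gives $\oint s\,\eta(k+1,k+1)=0$. This contradicts (\ref{comm}).
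\end{proof}

We write $r=|q|$ and use the sections $r=\text{const}$.

\begin{lem}\label{harm}
Let $V^0$ be ellipsoidal with leading form $\frac12r^k$. Let $W$ be the leading form of $V-V^0$, of degree $j<k$. On a plane through $c$, write $W=r^j\sum_mf_me^{\mathrm im\theta}$, where $m\equiv j$ modulo $2$. Suppose $m\neq0$ and $f_m\neq0$. Then $j\geq k-2$. Moreover $|m|=k-j$, except possibly when $(k,j)=(6,4)$.
\end{lem}

\begin{proof}
We use variation of constants as in (\ref{Mel}), but expand only in $\varepsilon$. The coefficient of $\varepsilon^{k-j}$ in $\rho^0(\gamma)^{-1}\rho(\gamma)$ is the Hamiltonian field of $\oint_\gamma W\,dr/\dot r$, computed on the orbits of $\frac12r^k$. For a commutator this function is constant.

On an orbit in the given plane with angular momentum $L$, the time is $dt_L=(1-r^k-L^2/r^2)^{-1/2}dr$. The angle is $\theta_0+Ls_L$, where $ds_L=dt_L/r^2$. Independence of $\theta_0$ gives
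$$\oint r^je^{\mathrm imLs_L}\,dt_L=0\quad\text{for small }L .$$
Both $s_L$ and $dt_L$ are even in $L$. The coefficient of $L$ gives $\oint s\,\eta(j+1,j+1)=0$. By Lemma \ref{beta} and (\ref{comm}), $j\geq k-2$.

The coefficient of $L^3$ gives $m^2\oint_\gamma s^3x^jdt=\alpha_\gamma$, where $\alpha_\gamma$ does not depend on $m$. The same relation holds for $m=k-j$. To see this, compare $\frac12r^k$ with one of its translates if $j=k-1$, and with some $\frac12E^A_{k/2}$ if $j=k-2$. It remains to show that $\oint s^3x^jdt\neq0$ for some commutator.

For $j=k-1$, the form $x^jdt$ is proportional to $dw$, and
$$\oint s^3dw=3\oint s^2d(1/x)=-6\oint s\,\eta(-2,-2).$$
For $j=k-2$, we have $d(w/x)=-ds-\frac{k-2}2x^jdt$ and $\oint s^3ds=0$, and
$$\oint s^3d(w/x)=\tfrac32\oint s^2d(1/x^2)=-3\oint s\,\eta(-3,-3).$$
Lemma \ref{beta} and (\ref{comm}) conclude, provided $k\neq6$ in the second case.
\end{proof}

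The exceptional case requires terms of second order in the perturbation.

\begin{lem}\label{sextic}
If $k=6$ and $V_5=0$, then $r^2$ divides $V_4$.
\end{lem}

\begin{proof}
Write $2V_j=r^jf_j(\theta)$, and put $\zeta=1/r$. Near one of the two points at infinity of $\Gamma$,
$$\dot r=\mathrm ir^3\big(1+\varepsilon^2f_4\zeta^2+\varepsilon^3f_3\zeta^3+\varepsilon^4f_2\zeta^4+O(\zeta^5)+\zeta^8\|L\|^2\big)^{1/2}.$$
Make the canonical shift $L=L'+\partial_\theta G$, $\dot r=p_r'+\partial_rG$, where
$$G=\mathrm i\big(\tfrac14r^4+\tfrac14\varepsilon^2f_4r^2+\tfrac12\varepsilon^3f_3r\big).$$
Then $\zeta^8\|L\|^2=-\frac1{16}\varepsilon^4\zeta^4\|df_4\|^2+O(\zeta^5)$. The Hamiltonian becomes
$$-p_r'\,dr=\mathrm i\,\varepsilon^4g(\theta)\frac{d\zeta}\zeta+K',\qquad g=\tfrac12f_2-\tfrac1{32}\big(\|df_4\|^2+4f_4^2\big),$$
where $K'$ is holomorphic at $\zeta=0$.

Transport all holonomies to the section $\zeta=0$ by the flow of $K'$. The holonomy of a small loop around $\zeta=0$ becomes $\mathrm{id}+C\varepsilon^4X_g+O(\varepsilon^5)$, with $C\neq0$. A power of this loop lies in $\Pi$. Hence $\rho(\gamma)|_{\varepsilon=0}$ preserves $X_g$, and so preserves $g$, for every $\gamma\in\Pi$. For $\varepsilon=0$, the transport and all the holonomies are flows of functions of $\|L\|^2$, so the transport does not change $\rho(\gamma)|_{\varepsilon=0}$. To first order in $L$, this map moves $\theta$ by $\oint_\gamma ds$ times the vector dual to $L$. Some period of $ds$ is non-zero, so $g$ is constant.

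Put $W=2V_4$. As $g$ is constant, the function
$$r^2\big(\|df_4\|^2+4f_4^2\big)=|\nabla(W/r^2)|^2=\frac{r^2|\nabla W|^2-12W^2}{r^6}$$
is a polynomial. So $r^2$ divides $W^2$. Since $n\geq2$, it is irreducible over $\R$, and it divides $W$.
\end{proof}

\begin{prop}\label{ell}
If $N=\Nr\neq0$, then $V$ is ellipsoidal and $V_k=\frac12|q|^k$.
\end{prop}

\begin{proof}
A translation adds an arbitrary term $r^{k-2}\langle q_0,q\rangle$ to $V_{k-1}$. So we may assume that $V_{k-1}$ has zero $1$-jet at $c$. By Lemma \ref{harm}, on each plane through $c$ it has only the harmonics $m=\pm1$. It has a double zero at $c$, so it vanishes. Thus $V_{k-1}=0$.

By (\ref{Ej}), we can choose $A$ so that the part $W$ of degree $k-2$ of $V-\frac12E^A_{k/2}$ has zero $2$-jet at $c$. On each plane through $c$, it has only the harmonics $m=0,\pm2$. This follows from Lemma \ref{harm} if $k\neq6$, and from Lemma \ref{sextic} if $k=6$. It has a triple zero at $c$, so $W=0$.

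Finally, let $V^0$ be a combination of the $E_i^A$ such that $V-V^0$ has degree $j\leq k-3$. By Lemma \ref{harm}, the leading form of $V-V^0$ is a multiple of $r^j$. So $j$ is even, and we can lower the degree by adding a multiple of $E^A_{j/2}$ to $V^0$. After finitely many steps $V=V^0$.
\end{proof}

\section{The classification}

Propositions \ref{ico}, \ref{split}, \ref{mixed}, \ref{par} and \ref{ell} together give the following statement. It uses a single orbit.

\begin{thm}\label{one}
Let $V$ be a real polynomial of degree $k\geq5$ which is abelian along a maximal direction $c$. Then $V=V'\oplus V''$, where the space of $V'$ contains $c$, and $V'$ is a polynomial in one variable, an ellipsoidal potential or a paraboloidal potential. The leading form of $V'$ is a multiple of $x^k$, of $|q|^k$ or of $P_k^0$ respectively.
\end{thm}

Our main results follow.

\begin{thm}\label{main}
A real polynomial $V$ on $\R^n$ is rationally integrable if and only if
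$$V=V^{(1)}\oplus\dots\oplus V^{(l)}\oplus W,$$
where each $V^{(i)}$ is a polynomial in one variable, an ellipsoidal potential or a paraboloidal potential, and $W$ is absent or is a rationally integrable potential of degree at most $4$.

In particular, if $V$ is indecomposable of degree at least $5$ and $n\geq2$, the following are equivalent:
\begin{enumerate}
\item $V$ is rationally integrable;
\item $V$ is ellipsoidal or paraboloidal;
\item $V$ has $n$ independent polynomial first integrals in involution, of degree at most $2$ in $\dot q$.
\end{enumerate}
\end{thm}

\begin{proof}
Such a sum is integrable by Lemma \ref{sum}. Conversely, let $V$ be rationally integrable of degree at least $5$. By Theorems \ref{MRS} and \ref{one}, $V=V'\oplus V''$, with $V'$ of one of the three kinds. By Lemma \ref{sum}, $V''$ is rationally integrable. We conclude by induction on $n$.
\end{proof}

\begin{cor}
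A real polynomial potential of degree at least $5$ in the plane has a rational first integral independent of $H$ if and only if it separates in Cartesian, polar, parabolic or elliptic coordinates.
\end{cor}

\begin{thm}\label{homog}
For a real homogeneous polynomial $V$ of degree $k\geq5$ on $\R^n$, the following are equivalent:
\begin{enumerate}
\item $V$ is meromorphically integrable;
\item $V$ is abelian along every real Darboux direction;
\item $V$ is an orthogonal sum of real multiples of potentials of the forms
$$x^k,\qquad|q|^k\ \ (k\text{ even}),\qquad\sum_i\binom{k-i}{i}4^{-i}x^{k-2i}|y|^{2i},$$
where $x$ is one variable and $q$, $y$ are vectors of any dimension;
\item $V$ has $n$ independent polynomial first integrals in involution, of degree at most $2$ in $\dot q$.
\end{enumerate}
\end{thm}

\begin{proof}
The implications $3\Rightarrow4\Rightarrow1\Rightarrow2$ are contained in Section 2. Assume 2 and $V\neq0$. Theorem \ref{one} gives $V=V'\oplus V''$, with $V'$ as in 3. A Darboux direction of $V''$ is a Darboux direction of $V$. So $V''$ satisfies 2, and we conclude by induction on $n$.
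\end{proof}

\begin{rem}
The jets of the holonomy are homomorphic images of the monodromy of the variational equations. So condition 2 holds as soon as the Galois groups of the variational equations of all orders have abelian Lie algebras (see the first paragraph of the proof of Theorem \ref{MRS}). For these potentials, Theorem \ref{homog} is therefore a converse to the Morales--Ramis--Sim\'o theorem.
\end{rem}

\begin{rem}
The hypotheses on the degree and on the coefficients are needed. The real potentials $16x^3+3xy^2$ and $8x^4+6x^2y^2+y^4$ are integrable, with an integral that is genuinely quartic in the momenta; see \cite{Hi,NY}. The complex potential $(x-\mathrm iy)^2(x+\mathrm iy)^5$ is also integrable by a quartic integral \cite{NMP}.
\end{rem}

\section{Conclusion}

For real polynomials of degree at least five, the variational equations along one well-chosen line determine a separable summand of an integrable potential. The first order leaves finitely many eigenvalues. The cubic and quartic terms of the reduced form decide which of them can occur together. The higher orders then fix the summand. In particular, an indecomposable integrable potential of degree at least five never needs an integral of degree more than two in the momenta. For given $n$ and $k\geq5$, integrability of an indecomposable potential is a semi-algebraic condition on its coefficients, and so it can be decided.

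Three questions are left open. The first is the classification in degrees $3$ and $4$. There, forms such as $\eta(-2,-2)$ and $\eta(-1,-3)$ no longer give obstructions, and the eigenspaces can be coupled. The second concerns complex coefficients, for which neither a maximal direction nor (\ref{pos}) is available. The third is whether Theorem \ref{main} holds for meromorphic integrals of non-homogeneous potentials. Our argument uses rationality to pass to the limit $\varepsilon=0$.

\section*{Appendix: Separation of Variables and the Morales--Ramis--Sim\'o Theorem}

\subsection*{A.1\quad Separation of variables}

Let $\Delta(\lambda)=1-\langle(\lambda-A)^{-1}q,q\rangle$ in the ellipsoidal case, and $\Delta(\lambda)=\lambda-x-\frac14\langle(\lambda-A)^{-1}y,y\rangle$ in the paraboloidal case. Up to a constant, the potential is the sum of the residues of $\phi/\Delta$ at the zeros $\lambda_i$ of $\Delta$, for some polynomial $\phi(\lambda)$. The resolvent identity gives
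$$\langle\nabla\Delta(\lambda),\nabla\Delta(\lambda')\rangle=C\,\frac{\Delta(\lambda)-\Delta(\lambda')}{\lambda-\lambda'},$$
with $C=4$, resp.\ $C=1$. If $A$ has simple spectrum, the $\lambda_i$ are therefore orthogonal coordinates. With $\pi_i$ the conjugate momenta,
$$H=\sum_i\frac{\frac C2\pi_i^2+\phi(\lambda_i)}{\Delta'(\lambda_i)},\qquad\Delta'(\lambda_i)=\frac{\prod_{j\neq i}(\lambda_i-\lambda_j)}{\det(\lambda_i-A)}.$$
This has St\"ackel form, so there are $n$ independent quadratic integrals in involution.

If $A$ has a multiple eigenvalue $\alpha$, use polar coordinates in its eigenspace. The potential depends only on the radius. The centrifugal term is obtained by adding to $\phi$ a multiple of $(\lambda-\alpha)^{-2}$, proportional to the squared angular momentum. The squared angular momenta of a flag in the eigenspace supply the missing integrals. All these integrals are polynomial, because the Killing tensors of $\R^n$ and the potential are polynomial.

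\subsection*{A.2\quad Proof of Theorem \ref{MRS}}

Let $G_m$ be the Zariski closure of the group of $m$-jets of the holonomy. The map $G_{m+1}\to G_m$ is onto. Its kernel is unipotent, hence connected. So $G_m^\circ$ is the inverse image of $G_1^\circ$, and it is enough to prove that each $\mathrm{Lie}(G_m)$ is abelian.

In the rational case, put $\varepsilon=\delta^2$; this does not change the holonomy group. The functions $f_i(q/\delta^2,\dot q/\delta^k)$ are first integrals for $V^\varepsilon$. The map $(q,\dot q,\delta)\mapsto(q/\delta^2,\dot q/\delta^k)$ is dominant on the hypersurface of energy $\frac12$. So these integrals are defined, and have isotropic levels for fixed $\delta$, at the generic points of this hypersurface. In the homogeneous meromorphic case, the same holds on all but countably many energy levels, and a dilation brings one of the good levels to $\frac12$.

The set of exceptional points is invariant under the flow, so it does not contain the section on which $\rho$ acts. On this section we get meromorphic germs $f_i$, invariant under the holonomy. At a generic point, the common kernel of $d\delta$ and the $df_i$ is isotropic.

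Invariance of $\delta$, of the $f_i$, and of $\omega$ modulo $d\delta$ is expressed by polynomial equations on jets. These equations hold on the groups $G_m$. Let $Z,Z'$ be formal vector fields in $\varprojlim\mathrm{Lie}(G_m)$. They kill $\delta$ and the $f_i$, so $\omega(Z,Z')=0$. They preserve $\omega$ modulo $d\delta$, so $[Z,Z']$ is, up to sign, the Hamiltonian field of $\omega(Z,Z')$. Hence $[Z,Z']=0$. The inverse limit maps onto each $\mathrm{Lie}(G_m)$, which is therefore abelian.\qed

\end{document}
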